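\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsfonts}

\newcommand{\until}{\upharpoonright}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Maj}{Maj}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Martin's conjecture and joins with random sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a cone, a Turing invariant function either computes its argument or takes values that are random for one fixed probability measure. This holds for Borel functions, and for all functions under determinacy. Consequently, Part~1 of Martin's conjecture fails if and only if, over some fixed base, a set that is Martin-L\"of random relative to $x$ can be chosen in a way that depends only on the degree of $x$. We do not decide whether such a choice exists.
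\end{abstract}

\maketitle

\section{Introduction}

Much can be learned about a Turing degree from its joins. Posner and Robinson showed that every non-computable set below $\emptyset'$ joins some incomplete set to $\emptyset'$ \cite{PR}. Day and Miller showed that the partner can be taken Martin-L\"of random exactly when the given set is not $K$-trivial \cite{DM}. The Posner--Robinson theorem is one of the few tools available for Martin's conjecture, the proposed classification of the definable operations on the Turing degrees. In this paper, we apply joins with random sets to that conjecture. We will show that every counterexample to its first part has random values.

A function $f\colon 2^\omega\to 2^\omega$ is \textit{Turing invariant} if $x\equiv_T y$ implies $f(x)\equiv_T f(y)$. A property holds \textit{on a cone} if it holds of all $x$ that compute some fixed set. \textit{Part~1 of Martin's conjecture} asserts, under the axiom of determinacy ($\mathsf{AD}$), that for every Turing invariant $f$, either $f(x)\ge_T x$ on a cone or the degree of $f(x)$ is constant on a cone. It is open even for Borel functions. Marks, Slaman and Steel give a survey \cite{MSS}.

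Each known case puts a hypothesis on $f$. Slaman and Steel proved Part~1 for uniformly invariant functions and for functions with $f(x)\le_T x$ \cite{SS}. Lutz and Siskind proved it for order-preserving functions and for \textit{measure-preserving} functions, those that compute each fixed set on a cone \cite{LS}. Recently, Steifer proved that the range of a countable-to-one Borel Turing invariant function meets every cone, and deduced that Turing equivalence is not a universal countable Borel equivalence relation \cite{Steifer}. Our theorem needs no such hypothesis.

We work in $\mathsf{ZF}+\mathsf{DC}$. Throughout, \emph{either all Turing invariant functions and sets under discussion are Borel, or $\mathsf{AD}$ holds}. In both cases the games that we use are determined \cite{Martin75} and the sets that we use are measurable \cite{MS}. We also have Martin's cone theorem: a Turing invariant set either contains a cone or is disjoint from one \cite{Martin68}. For background on algorithmic randomness, see Downey and Hirschfeldt \cite{DH}.

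\begin{definition}
Let $\nu$ be a Borel probability measure on $2^\omega$. Suppose that $x$ \textit{computes $\nu$}, meaning that it uniformly computes the measures of the cylinders. A \textit{$\nu$-Schnorr test relative to $x$} is a uniformly $\Sigma^0_1(x)$ sequence of classes $V_n$ whose measures are uniformly $x$-computable and satisfy $\nu(V_n)\le 2^{-n}$. A set is \textit{$\nu$-Schnorr random relative to $x$} if it lies outside $\bigcap_n V_n$ for every such test.
\end{definition}

\begin{theorem}\label{thm: main}
Let $f$ be Turing invariant. Then one of the following holds:
\begin{enumerate}
\item $f(x)\ge_T x$ on a cone.
\item There is a Borel probability measure $\nu$ on $2^\omega$ such that, on a cone, $f(x)$ is $\nu$-Schnorr random relative to $x$.
\end{enumerate}
\end{theorem}

Part~1 says exactly that $\nu$ can be taken purely atomic. The atomless case has a normal form, so the whole of Part~1 comes down to one question about randomness.

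\begin{theorem}\label{thm: equivalence}
The following are equivalent:
\begin{enumerate}
\item Part~1 of Martin's conjecture fails.
\item There are a set $z$ and a Turing invariant $g$ such that, for all $x$ on a cone, $g(x)\equiv_T z\oplus r$ for some $r$ that is Martin-L\"of random relative to $x$.
\end{enumerate}
\end{theorem}

Lutz and Siskind recast Part~1 as a statement about the images of Martin's cone measure \cite{LS}. The filters given by Lebesgue measure and by Baire category are the natural test cases. To our knowledge, the link between the first of these and an invariant choice of random sets is an observation of Marks (see \cite{LS}). We will show that every image of the cone measure, other than itself, comes from a probability measure. In particular, Baire category does not occur. We will also obtain a common extension of the theorems for functions below the identity and for measure-preserving functions. We do not prove Part~1 itself.

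\section{Proving constancy along random joins}

\begin{theorem}\label{thm: ae}
Let $f$ be Turing invariant and let $z$ be any set. Either $f(z\oplus r)$ lies in a single degree for almost every $r$, or $f(z\oplus r)\ge_T z\oplus r$ for almost every $r$.
\end{theorem}

This theorem supplies the hypothesis for the game in the next section. Its proof combines several older ideas. Bard showed that if the reductions between the values of a non-constant $f$ are given uniformly, then $f(x)$ computes $x$ \cite{Bard}. We only have reductions that are usually correct, and errors build up when they are composed. We remove the errors by majority vote, as in Sacks's theorem on the measure of upper cones \cite{Sacks} and von Neumann's work on unreliable circuits \cite{vN}. The voters are supplied by a commuting group action with spectral gap, a device taken from Popa's rigidity theory \cite{Popa}. The injective case, Lemma~\ref{lem: injective}, is an almost-everywhere form of Steifer's theorem \cite{Steifer}, and we claim no priority for that case.

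Fix $f$. Call $z$ \textit{active} if the first alternative of Theorem~\ref{thm: ae} fails. The set of $r$ for which $f(z\oplus r)$ has a given degree is closed under finite changes. So if $z$ is active, each such set is null by the zero-one law.

\begin{lemma}\label{lem: active}
If $z$ is active, then $z\oplus s$ is active for almost every $s$.
\end{lemma}
\begin{proof}
Otherwise, by the zero-one law, $z\oplus s$ is inactive for almost every $s$. Choose $s,s',r,r'$ independently at random. Almost surely $f(z\oplus s\oplus r)\equiv_T f(z\oplus s\oplus r')$. By Turing invariance the two random arguments can be exchanged, so almost surely $f(z\oplus s\oplus r')\equiv_T f(z\oplus s'\oplus r')$ as well. Thus $f(z\oplus s\oplus r)\equiv_T f(z\oplus s'\oplus r')$ almost surely, and $z$ is inactive by Fubini's theorem.
\end{proof}

Let $H$ be the free group on $m=300$ generators, with identity $1_H$, and let $T$ consist of the generators and their inverses. Let $X=2^{\Z\times H}$ with the uniform measure $\mu$. We identify $X$ with $2^\omega$ by a computable bijection of the coordinates. For $x\in X$, we call $x_j=x(j,\cdot)$ the $j$th \textit{column} of $x$. Define
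\[
(Sx)(j,h)=x(j+1,h),\qquad (tx)(j,h)=x(j,t^{-1}h)\quad (t\in H).
\]
These are computable bijections that preserve $\mu$, and $S$ commutes with each $t$. For $D\subseteq X$, let
\[
D^+=\{x\colon tx\in D\text{ for at least a quarter of the }t\in T\}.
\]

\begin{lemma}\label{lem: expansion}
If $\mu(D)\le 1/8$, then $\mu(D^+)\le\mu(D)/2$.
\end{lemma}
\begin{proof}
Let $M$ be the operator on $L^2(X)$ that averages over $T$. The functions of mean zero have an orthonormal basis of Walsh functions, indexed by the non-empty finite subsets of $\Z\times H$. The group $H$ permutes these subsets freely, because it is torsion-free. So this subspace is a direct sum of copies of $\ell^2(H)$. Kesten proved that averaging over $T$ has norm $\sqrt{2m-1}/m$ on $\ell^2(H)$ \cite{Kesten}, and this is less than $1/12$. On $D^+$ we have $M1_D-\mu(D)\ge 1/8$. By Chebyshev's inequality,
\[
\mu(D^+)\le 64\,\|M(1_D-\mu(D))\|_2^2\le\frac{64}{144}\,\mu(D).\qedhere
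\]
\end{proof}

In the rest of this section, $g\colon X\to 2^\omega$ is measurable. We say that $g$ \textit{respects} a $\mu$-preserving bijection $\gamma$ if $g(\gamma x)\equiv_T g(x)$ for almost every $x$. We call $g$ \textit{injective} if it is injective on a conull set.

Our Turing functionals have two oracles, $y\in 2^\omega$ and $x\in X$. Given functionals $\Theta_t$ for $t\in T$, the functional $\Maj_t\Theta_t$ runs all of them on its input and waits until more than half return the same value. If more than half of the $\Theta_t$ compute the same set, then $\Maj_t\Theta_t$ computes that set, whatever the others do. Divergence always counts as an error.

\begin{lemma}\label{lem: step}
Let $\eps>0$.
\begin{enumerate}
\item Outside a set of measure $\eps$, any measurable $e\colon X\to\omega$ agrees with a function of finitely many bits of $x$. If $g$ is injective, the same holds with $g(x)$ in place of $x$.
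\item If $g$ respects $\gamma$, then there is a functional $\Psi$ such that $\Psi(g(x),x)=g(\gamma x)$ outside a set of measure $\eps$, and $\Psi$ reads only a fixed finite set of bits of $x$. If $g$ is injective, then $\Psi$ need not read $x$ at all.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lusin's theorem, there is a compact set of measure at least $1-\eps$ on which $e$ and $g$ are continuous. If $g$ is injective, we can make it injective on this set. The level sets of $e$ divide the compact set into finitely many disjoint compact pieces, which can be separated by clopen sets. In the injective case, so can their images under $g$. This proves (1). For (2), apply (1) to the least index $e(x)$ of a reduction of $g(\gamma x)$ to $g(x)$.
\end{proof}

Composing $n$ such functionals could give an error of $n\eps$. The next lemma keeps the error independent of $n$.

\begin{lemma}\label{lem: transport}
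Suppose that $g$ respects $S$ and every $t\in T$, and let $\eps>0$. There are $L\in\omega$ and a computable sequence of functionals $A_n$ such that, for all $n$,
\begin{enumerate}
\item $A_n(g(x),x)=g(S^nx)$ outside a set of measure $\eps$.
\item $A_n$ reads $x$ only in columns $j\le n+L$.
\end{enumerate}
If $g$ is injective, then the $A_n$ need not read $x$ at all.
\end{lemma}
\begin{proof}
We may assume that $\eps\le 1/8$. For each $\gamma\in T\cup\{S\}$, take $\Psi_\gamma$ from Lemma~\ref{lem: step} with error $\eps/(6|T|)$. Choose $L$ so that these functionals read $x$ only in columns $j\le L$. Let $A_0(y,x)=y$ and
\[
A_{n+1}(y,x)=\Maj_{t\in T}\ \Psi_{t^{-1}}\Bigl(\Psi_S\bigl(A_n(\Psi_t(y,x),tx),\,S^ntx\bigr),\,S^{n+1}tx\Bigr).
\]
Property (2) and the final claim follow by induction.

Let $D_n$ be the set on which (1) fails, so $D_0$ is empty. Assume that $\mu(D_n)\le\eps$. Outside a set of measure $\eps/2$, for every $t\in T$ the functional $\Psi_t$ is correct at $x$, $\Psi_S$ is correct at $S^ntx$, and $\Psi_{t^{-1}}$ is correct at $S^{n+1}tx$. For such an $x$ and $y=g(x)$, every $t$ with $tx\notin D_n$ votes for
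\[
g(t^{-1}S^{n+1}tx)=g(S^{n+1}x).
\]
These votes form a majority unless $x\in D_n^+$. By Lemma~\ref{lem: expansion}, $\mu(D_{n+1})\le\eps/2+\mu(D_n)/2\le\eps$.
\end{proof}

We also need to pass from computing each bit of $z$ with high probability to computing all of $z$ from a single oracle.

\begin{lemma}\label{lem: amplify}
Suppose that $g$ respects every $t\in T$. Let $\Theta_n$ be a computable sequence of functionals such that, for all sufficiently large $n$,
\[
\Theta_n(g(x),x,z\until n)=z(n)
\]
outside a set of measure $1/8$. Then $z\le_T g(x)\oplus x$ for almost every $x$. If $g$ is injective and the $\Theta_n$ do not read $x$, then $z\le_T g(x)$ for almost every $x$.
\end{lemma}
\begin{proof}
Fix $0<\delta\le 1/8$. Choose functionals $\Psi_t$ by Lemma~\ref{lem: step} so that the set $B_0$ on which at least one of them errs has measure at most $\delta/2$. In the injective case, choose them so that they do not read $x$. Let $B_{i+1}=B_0\cup B_i^+$. These sets increase, and $\mu(B_i)\le\delta$ by Lemma~\ref{lem: expansion}. Their union $B$ has measure at most $\delta$, and $B^+\subseteq B$ because $T$ is finite.

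Let $\Theta_n^0=\Theta_n$ and
\[
\Theta_n^{d+1}(y,x,\rho)=\Maj_{t\in T}\ \Theta_n^d(\Psi_t(y,x),tx,\rho).
\]
For a fixed large $n$, let $E_d$ be the set of $x\notin B$ for which $\Theta_n^d(g(x),x,z\until n)$ fails to return $z(n)$. Suppose that $x\in E_{d+1}$. As $x\notin B_0$, the functional $\Theta_n^d$ errs at $tx$ for at least half of the $t\in T$. As $x\notin B^+$, fewer than a quarter of the $tx$ lie in $B$. Hence $x\in E_d^+$. By Lemma~\ref{lem: expansion}, $\mu(E_d)\le 2^{-d}/8$.

Now take $d=n$. By the Borel--Cantelli lemma, for almost every $x\notin B$ we have $\Theta_n^n(g(x),x,z\until n)=z(n)$ for all sufficiently large $n$. This computes $z$ by recursion from a finite initial segment. Since $\delta$ was arbitrary, the lemma follows.
\end{proof}

We apply these lemmas twice. The first application is a cupping statement.

\begin{lemma}\label{lem: cup}
If $z$ is active, then $z\le_T f(z\oplus r)\oplus r$ for almost every $r$.
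\end{lemma}
\begin{proof}
Let $g(x)=f(z\oplus x)$ for $x\in X$, and let $\eps=1/50$. Take $L$ and $A_n$ from Lemma~\ref{lem: transport}.

Let $(x,x')$ be a random pair of points that agree in the columns $j\le L$ and are independent in the other columns. Apply Lemma~\ref{lem: active}, with the shared columns as $s$. It shows that $g(x)\ne g(x')$ almost surely. So there is a $k$ such that $g(x)\until k=g(x')\until k$ with probability at most $\eps$. Choose $K>L$ and a function $p$ of finitely many bits, all in columns $-K\le j\le K$, such that $p(x)=g(x)\until k$ outside a set of measure $\eps$. Then
\begin{equation}\label{eqn: differ}
\Pr\,[\,p(x)=p(x')\,]\le 3\eps.
\end{equation}

For $n\in\omega$, let the $n$th \textit{block} consist of the columns $j$ with $nK+L<j\le(n+1)K+L$. Define $\theta\colon X\to X$ by
\[
(\theta x)_j=\begin{cases}x_j+x_{-j}\pmod 2&\text{if $j$ is in the $n$th block and $z(n)=1$,}\\ x_j&\text{otherwise.}\end{cases}
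\]
This is a $z$-computable involution that preserves $\mu$, so $g$ respects it. Let $\Psi$ be given by Lemma~\ref{lem: step} for $\theta$, with error $\eps$. Define $\theta_n$ in the same way as $\theta$, but changing only the blocks before the $n$th. Then $\theta_nx$ is uniformly computable from $x$ and $z\until n$, and it agrees with $\theta x$ in the columns $j\le nK+L$.

Let $\Theta_n(y,x,z\until n)$ compute the two strings
\[
A_{nK}(\Psi(y,x),\theta_nx)\until k\qquad\text{and}\qquad p(S^{nK}\theta_nx),
\]
and return $0$ if they are equal and $1$ otherwise.

To estimate its error, put $u=S^{nK}\theta x$ and $u'=S^{nK}\theta_nx$. The functional $A_{nK}$ reads only columns in which $\theta_nx$ and $\theta x$ agree. So when $y=g(x)$, the first string equals $g(u)\until k$ outside a set of measure $2\eps$, and it equals $p(u)$ outside a set of measure $3\eps$. The second string is $p(u')$.

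If $z(n)=0$, then $u$ and $u'$ agree in the columns up to $K$, so $p(u)=p(u')$. Suppose that $z(n)=1$ and $n\ge 2$. The columns $-K,\dots,K$ of $u$ and $u'$ come from positive columns of $x$. They agree up to column $L$. In the columns $L+1,\dots,K$ they have the forms $x_j+x_{-j}$ and $x_j$, which are independent and uniform. Different columns are independent. Hence the restriction of $(u,u')$ to these columns has the same distribution as that of the pair in \eqref{eqn: differ}. In either case the error is at most $6\eps<1/8$, and Lemma~\ref{lem: amplify} applies.
\end{proof}

\begin{lemma}\label{lem: injective}
Suppose that $g$ is injective and respects every $z$-computable $\mu$-preserving bijection with a $z$-computable inverse. Then $z\le_T g(x)$ for almost every $x$.
\end{lemma}
\begin{proof}
Let $\theta$ flip the bit $x(n,1_H)$ for every $n\in\omega$ with $z(n)=1$. Let $\eps=1/40$. By Lemmas~\ref{lem: step} and~\ref{lem: transport}, there are functionals $\varphi$, $\Psi$ and $A_n$ that read only their first oracle and satisfy
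\[
\varphi(g(x))=x(0,1_H),\qquad\Psi(g(x))=g(\theta x),\qquad A_n(g(x))=g(S^nx),
\]
each outside a set of measure $\eps$. Put
\[
\Theta_n(y)=\varphi(A_n(y))+\varphi(A_n(\Psi(y)))\pmod 2.
\]
Outside a set of measure $5\eps$, we have $\Theta_n(g(x))=x(n,1_H)+(\theta x)(n,1_H)=z(n)$. Now apply Lemma~\ref{lem: amplify}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: ae}]
Let $z$ be active. By Lemmas~\ref{lem: active} and~\ref{lem: cup}, we have $s\le_T f(z\oplus s\oplus r)\oplus r$ for almost every pair $(s,r)$. Fix an $r$ for which this holds for almost every $s$. Let $e(s)$ be the least index of the reduction, and let
\[
g(s)=0^{e(s)}1\,{}^\frown f(z\oplus s\oplus r).
\]
Since $r$ is fixed, $g(s)$ determines $s$. So $g$ satisfies the hypotheses of Lemma~\ref{lem: injective}, and $z\le_T f(z\oplus s\oplus r)$ for almost every $s$. Note that $r$ was only used to see that $g$ is injective. It is not an oracle for this reduction. By Fubini's theorem, we have shown that every active $z$ is computable from $f(z\oplus r)$ for almost every $r$.

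Apply this to the active sets $z\oplus s$. For almost every $(s,r)$, the set $f(z\oplus s\oplus r)$ computes $z\oplus s$. By symmetry it also computes $r$.
\end{proof}

\begin{corollary}\label{cor: inactive}
Either $f(x)\ge_T x$ on a cone, or there is a $z_0$ such that no $z\ge_T z_0$ is active.
\end{corollary}
\begin{proof}
If the first alternative fails, then the cone theorem gives a $z_0$ such that $f(x)\not\ge_T x$ for all $x\ge_T z_0$. Now apply Theorem~\ref{thm: ae}.
\end{proof}

\section{Constructing the measure}

We will now turn the second alternative of Corollary~\ref{cor: inactive} into a measure. The tool is a game in which Player~II tries to trap $f(x)$ in small clopen sets. He does not choose these sets alone. He offers a list, and Player~I picks from it. If Player~I picks at random, then she wins, because $f$ does not respond to her coin tosses. By determinacy she has a winning strategy, and the measure will be read off from the sets that this strategy refuses to pick.

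The argument is guided by a theorem of Farah and Zapletal, which says that a suitably definable c.c.c.\ ideal having the Fubini property with the null ideal comes from a measure \cite{FZ}. We do not use that theorem. We do use Kelley's criterion for the existence of a measure \cite{Kelley}, in the form of the next lemma, and Bartoszy\'nski's trick of splitting a null set into even and odd blocks \cite{Bart}.

An \textit{$n$-list} is a sequence of $2^\ell$ clopen subsets of $2^\omega$, for some $\ell\ge 1$, such that no point belongs to more than a fraction $2^{-n}$ of the entries. Entries may be empty or repeated.

\begin{lemma}\label{lem: kelley}
Let $\mathcal C$ be a family of clopen sets such that no $n$-list has all of its entries in $\mathcal C$. Then there is a Borel probability measure that gives every member of $\mathcal C$ measure at least $2^{-n-1}$.
\end{lemma}
\begin{proof}
The space of probability measures on $2^\omega$ is compact, and each requirement is closed. So we may assume that $\mathcal C$ is finite and non-empty. If there is no such measure, then the minimax theorem gives a probability distribution on $\mathcal C$ that covers every point with probability less than $2^{-n-1}$. Approximating its weights by dyadic rationals gives an $n$-list with entries in $\mathcal C$.
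\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
By Corollary~\ref{cor: inactive}, we may assume that no $z\ge_T z_0$ is active.

In round $n$ of the game, Player~II plays an $n$-list and a bit $x(n)$. Player~I then picks an entry $C_n$ of the list and plays a bit $a(n)$. Player~II wins if
\[
a\le_T x\qquad\text{and}\qquad f(x)\in C_n\text{ for infinitely many }n.
\]
The moves can be coded by natural numbers, and the payoff set is Borel if $f$ is. So the game is determined.

\emph{Player~II has no winning strategy.} Suppose that $\tau$ is one, and let $z=z_0\oplus\tau$. For any set $r$, let Player~I play against $\tau$ as follows. She plays the bits of $a=z\oplus r$. When she is offered a list of length $2^\ell$, she uses the next $\ell$ unused bits of $r$ to pick an entry. The whole play is computable from $z\oplus r$. As Player~II wins, $a\le_T x$, and therefore $x\equiv_T z\oplus r$. Since $z$ is inactive, there is a countable set $W$ such that $f(x)\in W$ for almost every $r$.

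Each round uses at least one bit of $r$, so every bit of $r$ that appears in $a\until n$ has been used before round $n$. Hence the list in round $n$ depends only on bits already used, and for random $r$ the set $C_n$ is a uniformly random entry of it. A fixed $w$ therefore lies in $C_n$ with probability at most $2^{-n}$. By the Borel--Cantelli lemma, almost surely each $w\in W$ lies in only finitely many $C_n$. So Player~II almost surely loses, a contradiction.

\emph{Construction.} Fix a winning strategy $\sigma$ for Player~I. A \textit{prompt} consists of finitely many complete rounds played according to $\sigma$, together with a proposed next bit of $x$. Identify each prompt with a natural number $q$ coding it, and let $n(q)$ be the number of the round about to be played. Let $\mathcal C_q$ be the family of clopen sets that $\sigma$ never picks at $q$, whichever $n(q)$-list Player~II offers. The strategy picks something from every list, so no $n(q)$-list has all of its entries in $\mathcal C_q$. Let $\nu_q$ be given by Lemma~\ref{lem: kelley}, and let $\nu$ be a Borel probability measure with
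\[
\nu\ge\sum_q 2^{-q-1}\nu_q.
\]
Put $\delta(q)=2^{-q-n(q)-2}$. If $C$ is clopen and $\nu(C)<\delta(q)$, then $\nu_q(C)<2^{-n(q)-1}$, so $C\notin\mathcal C_q$. In other words:
\begin{equation}\label{eqn: force}
\text{if $\nu(C)<\delta(q)$, then some list makes $\sigma$ pick $C$ at $q$.}
\end{equation}
Such a list can be found by a search with oracle $\sigma$.

\emph{Verification.} Let $x$ compute $\sigma$ and $\nu$, and let $(V_n)$ be a $\nu$-Schnorr test relative to $x$. Write each $V_n$ as a disjoint union of clopen sets, uniformly computably in $x$, and arrange all of these sets in one sequence $(D_i)$. The sum $\sum_i\nu(D_i)=\sum_n\nu(V_n)$ is finite and $x$-computable. Every member of $\bigcap_nV_n$ lies in infinitely many $D_i$.

We define numbers $k_0<k_1<\cdots$, and let
\[
E_j=\bigcup\{D_i\colon k_j\le i<k_{j+1}\}.
\]
At the same time we build two plays against $\sigma$. In both, Player~II plays the bits of $x$. In round $n$, he makes $\sigma$ pick $E_{2n}$ in the first play and $E_{2n+1}$ in the second.

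At the start of stage $j$, the numbers $k_i$ for $i<j$ are defined, and the rounds that pick $E_i$ for $i<j-1$ have been played. The prompt $q_j$ at which $E_j$ is to be picked depends only on $x$ and on the rounds that pick $E_{j-2},E_{j-4},\dots$, so it is already known. Using $x$, find a $k_j$, larger than the earlier values, such that
\[
\sum_{i\ge k_j}\nu(D_i)<\delta(q_j).
\]
If $j>0$, this determines $E_{j-1}$, and $\nu(E_{j-1})<\delta(q_{j-1})$ by the choice of $k_{j-1}$. Use \eqref{eqn: force} to play the round that picks $E_{j-1}$.

Both plays are computable from $x$, so in each of them $a\le_T x$. Player~I wins both, so $f(x)$ lies in only finitely many $E_{2n}$ and only finitely many $E_{2n+1}$. It therefore lies in only finitely many $D_i$, and $f(x)\notin\bigcap_nV_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: equivalence}]
Assume (2). On a cone, $g(x)\not\le_T x$, so $g$ is not constant on any cone. If $x\ge_T z'$ is in the cone given by (2), then the corresponding $r$ is $2$-random relative to $z$. It is well known that $z\oplus r\not\ge_T z'$ for such an $r$ \cite{DH}. So $g(x)\not\ge_T x$, and $g$ is a counterexample to Part~1.

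Now let $f$ be a counterexample, and take $\nu$ from Theorem~\ref{thm: main}. By the cone theorem, $f$ avoids each fixed degree on a cone, and $\nu$ has only countably many atoms. So there is a $z$ computing $\nu$ such that, for all $y\ge_T z$, the set $f(y)$ is $\nu$-Schnorr random relative to $y$ and is not an atom. The function
\[
g(x)=z\oplus f(x')
\]
is Turing invariant. Fix $x\ge_T z$ and put $w=f(x')$.

For a string $\rho$, let $J_\rho\subseteq[0,1]$ be the closed interval of length $\nu([\rho])$ whose left endpoint is the measure of the set of sequences lexicographically to the left of $[\rho]$. The endpoints are uniformly $z$-computable, and intervals of incomparable strings have disjoint interiors. As $w$ is not an atom, the intervals $J_{w\until k}$ shrink to a point $r$.

Suppose that $r\in\bigcap_nU_n$, where $(U_n)$ is a Martin-L\"of test relative to $x$. Let $V_n=\bigcup\{[\rho]\colon J_\rho\subseteq U_n\}$. These classes are uniformly $\Sigma^0_1(x)$, they contain $w$, and $\nu(V_n)\le 2^{-n}$. Their measures are uniformly computable from $x'$. So they form a $\nu$-Schnorr test relative to $x'$ that captures $w$, which is impossible. Hence $r$ is Martin-L\"of random relative to $x$. In particular, $r$ is neither a dyadic rational nor an endpoint of any $J_\rho$. It follows that $w$ and the binary expansion of $r$ compute each other relative to $z$. Thus $g(x)\equiv_T z\oplus r$.
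\end{proof}

Every $\nu$-null class is captured by a $\nu$-Schnorr test relative to some oracle. So in the second alternative of Theorem~\ref{thm: main}, the function $f$ avoids each $\nu$-null class on a cone. This determines the possible images of the cone measure.

\begin{corollary}\label{cor: ultrafilter}
Let $f$ be Turing invariant, and let $\mathcal U$ consist of the Turing invariant sets $A$ such that $f(x)\in A$ on a cone. Then $\mathcal U$ consists either of the invariant sets that contain a cone, or of the invariant sets that are conull for some Borel probability measure. It is never the filter of comeager invariant sets.
\end{corollary}
\begin{proof}
By the cone theorem, $\mathcal U$ is a countably complete ultrafilter on the invariant sets. If $f(x)\ge_T x$ on a cone, then $\mathcal U$ contains every cone. This gives the first alternative. Cones with non-computable base are meager, so $\mathcal U$ is not the comeager filter in this case.

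Otherwise, take $\nu$ from Theorem~\ref{thm: main}. By countable completeness, there is an $A_0\in\mathcal U$ of least $\nu$-measure. We have $\nu(A_0)>0$, because no null set is in $\mathcal U$. For any $A\in\mathcal U$, minimality gives $\nu(A_0\setminus A)=0$. So every member of $\mathcal U$ is conull for $\nu$ conditioned on $A_0$. The converse holds because $\mathcal U$ is an ultrafilter.

For the last claim in this case, let $(\Phi_e)$ list the Turing functionals with values in $\omega$. Choose functions $h_e$ such that
\[
\nu\{w\colon\Phi_e^w(n)\!\downarrow\ >h_e(n)\}\le 2^{-n},
\]
and let $h$ dominate every $h_e$. Consider the sets that compute a function not dominated by $h$. They form a comeager invariant class, and this class is $\nu$-null by the Borel--Cantelli lemma. Hence it is not in $\mathcal U$.
\end{proof}

The next corollary says that a counterexample to Part~1 shares only a bounded amount of information with its argument.

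\begin{corollary}\label{cor: meet}
Let $f$ be Turing invariant. Either $f(x)\ge_T x$ on a cone, or there is a set $b$ such that, on a cone, every set computable from both $x$ and $f(x)$ is computable from $b$.
\end{corollary}
\begin{proof}
Assume that the first alternative fails, and take $\nu$ from Theorem~\ref{thm: main}. Call $y$ \textit{heavy} if $\nu\{w\colon\Phi_e^w=y\}>0$ for some $e$. There are countably many heavy sets. Let $b$ compute all of them, as well as the jump of a set that computes $\nu$.

Let $x\ge_T b$ lie in the cone given by Theorem~\ref{thm: main}, and suppose that $y=\Phi_e^{f(x)}$ is computable from $x$. The classes $\{w\colon\Phi_e^w\succeq y\until k\}$ are uniformly $\Sigma^0_1(x)$, they contain $f(x)$, and their measures are uniformly $x$-computable. If $y$ were not heavy, then these measures would tend to $0$. An $x$-computable subsequence would then be a $\nu$-Schnorr test relative to $x$ capturing $f(x)$. So $y$ is heavy, and $y\le_T b$.
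\end{proof}

Two of the earlier results are special cases. If $f(x)\le_T x$ on a cone, then in the second alternative $f(x)\le_T b$ on a cone, so $f$ is constant on a cone. This is the theorem of Slaman and Steel. If $f$ is measure-preserving, then $x$ and $f(x)$ both compute $b'$ on a cone, so the second alternative is impossible. This is the theorem of Lutz and Siskind.

Our method does not eliminate the functions in Theorem~\ref{thm: equivalence}(2). For such a $g$, Theorem~\ref{thm: ae} shows that the degree of $g(x\oplus r)$ is almost surely constant whenever $x$ is high enough. In the game, the moves of Player~II must be computable from $x$, so he can only use tests that $g(x)$ already passes. The obvious candidate is the relativized halting probability $\Omega^x$, and Downey, Hirschfeldt, Miller and Nies showed that this operator is not degree invariant \cite{DHMN}. Part~1 of Martin's conjecture is equivalent to the statement that every other candidate fails too.

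\end{document}
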